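\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand\Q{\mathbb Q}
\newcommand\HH{\mathcal H}
\newcommand\Sec{\mathcal S}
\newcommand\pr{\mathsf p}
\newcommand\Pf{\operatorname{Pf}}
\title[Exact correlations of self-avoiding walks]
{Exact critical correlations of\\ self-avoiding walks on the honeycomb lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We give a finite formula for the correlation functions of critical self-avoiding
walks on the infinite honeycomb lattice. It shows that the critical two-point
function takes all its values in the number field $\Q(\cos\frac{\pi}{24})$, and
computes it exactly at any distance.
\end{abstract}
\maketitle

\section{Introduction}
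Self-avoiding walks on the honeycomb lattice are critical at the fugacity
$x_c=1/\sqrt{2+\sqrt2}$, as predicted in \cite{Ni82} and proved in \cite{DCS}.
Their basic correlation function is
\[
G(v,v')=\sum_{\gamma:\,v\to v'}x_c^{|\gamma|},
\]
where $\gamma$ runs over self-avoiding walks and $|\gamma|$ is the number of steps.
The model belongs to an integrable family \cite{IK,Ni90,GM}, and for the six-vertex
model integrability leads to exact expressions for lattice correlations \cite{JM}.
One would therefore like to compute $G$. For a long time, however, even the finiteness
of this sum was open in two dimensions \cite[sect.~1.4]{MS}. On the honeycomb lattice
it follows from the recent preprints \cite{OA1,OA2}, which determine several critical
exponents. They construct the polynomial ground state of the model on a cylinder, and
obtain finite-size formulae for polygons through one or two marked edges. As far as we
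know, the problem of evaluating $G(v,v')$ for general $v,v'$ has remained open.

Here we solve this problem, together with its analogue for any number of mutually
avoiding walks. All these correlations are algebraic numbers, and lie in a single field
of degree $8$, namely $\Q(\cos\frac\pi{24})=\Q(x_c,\sqrt3)$. At graph distance one and
two, the values of $G$ are
\begin{equation}\label{eq:values}
G_1=\frac53\,x_c=0.90199\ldots,\qquad
G_2=\frac{256(\sqrt3+\sqrt6)-460-401\sqrt2}{54}=0.80323\ldots
\end{equation}
The first value says that the length-weighted polygon series equals $2-\sqrt2$ at
$x_c$. It is closely tied to the one-edge identities of \cite{OA1,OA2}, and we do not
claim it as new.

The proof uses the exchange and recurrence relations of polynomial solutions of the
quantum Knizhnik--Zamolodchikov equation. This method goes back to \cite{DFZJ}; see
\cite{ZJ} for fusion and wheel conditions in type A, and \cite{FN,GN} for dilute loop
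models. There are two new steps. We show that on a cylinder of any size, every local
correlation is a linear combination of the same finitely many products of two Pfaffians,
with coefficients independent of the size. We then find the limits of these products.

Section~\ref{sec:model} defines the model and lists the results that we use without
proof. The only difficult one is the decay \eqref{eq:wind} of the weight of winding
polygons, taken from \cite{OA1}. Section~\ref{sec:main} states and proves the formula.
The values \eqref{eq:values} are derived in appendix~\ref{app}.

\section{Walks and link patterns}\label{sec:model}
\subsection{Exterior weights}\label{sec:ext}
We view the honeycomb lattice as dual to the tiling of the plane by unit equilateral
triangles, with one direction of sides horizontal. A {\em port}\/ is the midpoint of a
side. An {\em arc}\/ is a self-avoiding path between two ports, and has weight $x_c$ per
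visited vertex.

A {\em link pattern}\/ is a noncrossing partial matching of $n$ points on a circle. Its
unmatched points are called vacant and the others occupied. Let $\HH_n$ be the vector
space with basis the link patterns, and $\varnothing$ the pattern with no links.

Let $\Lambda_r$ be the rhombus of side $r$, made of $2r^2$ triangles, whose long diagonal
is vertical. Number its $4r$ ports counterclockwise from the top corner. Define $Z_\pi$
to be the total weight of the families of disjoint arcs {\em outside}\/ $\Lambda_r$ which
connect these ports according to $\pi$, and put $Z^{(r)}=\sum_\pi Z_\pi\,\pi$.

By a {\em correlation}\/ we mean the sum of $x_c^{|\gamma_1|+\cdots+|\gamma_m|}$ over all
tuples of disjoint self-avoiding walks with prescribed endpoints. One may also require the
walks to use, or to avoid, finitely many given edges. Choose $\Lambda_r$ containing all
these data, and cut the walks along its boundary. Whether an interior and an exterior
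configuration fit together depends on the latter only through its link pattern. Hence
every correlation has the form
\begin{equation}\label{eq:cut}
\sum_\pi I_\pi(x_c)\,Z_\pi ,
\end{equation}
where $I_\pi\in\mathbb Z[x^{\pm1}]$ is given by a finite enumeration inside $\Lambda_r$.
It is thus enough to compute $Z^{(r)}$.

\subsection{Integrable weights}
Set $\lambda=\pi/8$ and $q=e^{2i\lambda}$, so that $q^8=1$ and $x_c=1/(2\cos\lambda)$.
A rapidity $z=e^{2i\theta}$ always comes with the square root $e^{i\theta}$, and
multiplication by $q^j$ means $\theta\mapsto\theta+j\lambda$.

A {\em cell}\/ is a square with ports $\mathrm{L,B,R,T}$ (left, bottom, right, top).
For $s=e^{2i\theta}$, let $B(s)$ be the linear combination of link patterns of the cell
in which $\varnothing$ has coefficient $1$ and the other coefficients are as follows,
with $\rho=\sin(2\lambda+\theta)\sin(3\lambda+\theta)$:
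\begin{align*}
\mathrm{LT}\text{ or }\mathrm{BR}:&\quad a=\sin2\lambda\,\sin(3\lambda-\theta)/\rho,&
\mathrm{LT}\text{ and }\mathrm{BR}:&\quad a'=\sin(2\lambda-\theta)\sin(3\lambda-\theta)/\rho,\\
\mathrm{LB}\text{ or }\mathrm{TR}:&\quad b=\sin2\lambda\,\sin\theta/\rho,&
\mathrm{LB}\text{ and }\mathrm{TR}:&\quad b'=-\sin\theta\,\sin(\lambda-\theta)/\rho,\\
\mathrm{LR}\text{ or }\mathrm{BT}:&\quad c=\sin\theta\,\sin(3\lambda-\theta)/\rho .
\end{align*}
Diagrams are composed by gluing. The result is zero if an occupied port meets a vacant
one, or if a closed loop appears. At $s=q$ (resp.\ $q^2$) the cell consists of two
triangles of the honeycomb model, one of which carries the ports $\mathrm{L,T}$
(resp.\ $\mathrm{L,B}$).

We regard $B(y/w)$ as an operator, the {\em swap}, from two neighboring points
$(\mathrm L,\mathrm B)$ with rapidities $(w,y)$ to two points $(\mathrm T,\mathrm R)$ with
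rapidities $(y,w)$. Its denominator is
\[
d(y,w)=(y-q^5w)(y-q^6w).
\]
We also need two injective maps. The map $C$ inserts two neighboring points, either both
vacant or linked to each other, with coefficient $1$ in each case. The map $P$ turns one
point into two by attaching a triangle, which is empty (weight $1$) or contains one of its
three arcs (weight $x_c$). With $^t$ denoting the exchange of inputs and outputs, one has
\begin{gather}
B(1)=1,\qquad B(q^2)=PP^t,\qquad B(q^3)=CC^t,\qquad B(s)B(1/s)=1,\label{eq:special}\\
B_1(s)B_2(ss')B_1(s')=B_2(s')B_1(ss')B_2(s),\label{eq:ybe}\\
B_2(s)B_1(q^3s)(1\otimes C)=C\otimes1,\qquad
B_2(s/q)B_1(qs)(1\otimes P)=(P\otimes1)B(s),\label{eq:slide}
\end{gather}
where $B_i$ acts on the points $i,i+1$. These are the standard local relations of the
dilute loop model \cite{Ni90,MDP}; our conventions are those of \cite[sect.~2.1]{OA2}.

\subsection{A Pfaffian}
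Let $h(y,w)=y^2+\sqrt2\,yw+w^2$ and $K(y,w)=(y^2-w^2)/h(y,w)$, and define
\[
Q(z_1,\ldots,z_n)=\prod_{i<j}\frac{h(z_i,z_j)}{z_i-z_j}\ \Pf\big(K(z_i,z_j)\big).
\]
In odd size, a skew matrix is always bordered by a last column of $1$'s before taking its
Pfaffian. By \cite[sect.~2.2]{OA2}, $Q$ is a symmetric polynomial, homogeneous of degree
$\binom n2$, of degree at most $n-1$ in each variable, and
\begin{equation}\label{eq:Qrec}
\begin{aligned}
Q(q^3y,y,z)&=(1+q^3)\,y\prod_i d(z_i,y)\ Q(z),&\qquad Q(0,z)&=\prod_i z_i\ Q(z),\\
Q(qy,y/q,z)&=\sqrt2\,y\prod_i(z_i+y)\ Q(y,z),& [y^{n-1}]\,Q(y,z)&=Q(z).
\end{aligned}
\end{equation}
Here $z$ stands for the remaining variables.

\subsection{The cylinder}\label{sec:cyl}
The transfer matrix $T(z;t)$ acts on $\HH_n$ by attaching a closed row of cells
$B(z_1/t),\ldots,B(z_n/t)$. It preserves the coefficient of $\varnothing$, since closed
loops are discarded. By \eqref{eq:special} and \eqref{eq:ybe}, the $T(z;t)$ commute for
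different $t$, and are intertwined by swaps of neighboring $z_i$'s. By \eqref{eq:slide},
they are also intertwined by $C$ and $P$, whose new points carry the rapidities
$(q^3y,y)$ and $(qy,y/q)$ respectively.

For $z=1^L=(1,\ldots,1)$ and $t=q^{-1}$, we obtain the honeycomb cylinder whose
circumference consists of $L$ horizontal sides. We use two facts about it.
\begin{itemize}
\item The weights of families of disjoint arcs in the lower half-cylinder, sorted by link
pattern, are finite. They form the unique fixed vector of $T(1^L;q^{-1})$ whose coefficient
of $\varnothing$ is $1$ \cite[sect.~2]{OA2}.
\item Let $E_L$ be the total weight of noncontractible polygons through a given edge,
summed over the three directions of that edge. Then $E_L=L^{-2/3+o(1)}$ \cite{OA1}; see
sect.~1.2 there. We only need
\begin{equation}\label{eq:wind}
\lim_{L\to\infty}E_L=0.
\end{equation}
\end{itemize}

\section{The exact formula}\label{sec:main}
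\subsection{Exchange relation}
Given a vector of $\HH_n$ depending on $z$, divide each component by $\prod z_i^{1/2}$,
the product being over its occupied points. We call the results the {\em reduced
components}, and say that the vector is {\em polynomial}\/ if they are polynomials in $z$.
Inspection of the weights shows that $d(y,w)B(y/w)$ acts on reduced components by a matrix
of polynomials.

The following vector was constructed in \cite{OA1,OA2}. We include a proof of the precise
properties that we need.

\begin{proposition}\label{prop}
There is a unique $V(z)\in\HH_n$, rational in the $z_i^{1/2}$ over $\Q(e^{i\lambda})$, such
that $V_\varnothing=1$ and $T(z;t)V=V$ for all $t$. It satisfies
\begin{align}
V(\ldots,z_{i+1},z_i,\ldots)&=B_i(z_{i+1}/z_i)\,V(\ldots,z_i,z_{i+1},\ldots),\label{eq:exch}\\
V(z_2,\ldots,z_n,z_1)&=\varrho\,V(z_1,\ldots,z_n),\label{eq:cyc}
\end{align}
where $\varrho$ rotates link patterns, and at generic values of the variables
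\begin{equation}\label{eq:Vrec}
V(\ldots,q^3y,y,\ldots)=C\,V(\ldots),\qquad V(\ldots,qy,y/q,\ldots)=P\,V(\ldots,y,\ldots).
\end{equation}
As $z_i\to0$ or $\infty$, it tends to the vector $V$ of the other variables, with a vacant
point inserted at $i$. Finally, $\Psi=QV$ is polynomial.
\end{proposition}

\begin{proof}
{\em Step 1: existence.} Call $z$ {\em regular}\/ if $1$ is an algebraically simple
eigenvalue of $T(z;t)$ for some $t$. This is an open condition, preserved by invertible
swaps. Near a regular point the normalized eigenvector is holomorphic, and it does not
depend on $t$ by commutativity. We use the following reduction rule.

\smallskip
\noindent$(*)$ {\em Suppose that $z$ contains a neighboring pair $(q^3y,y)$ or $(q^2y,y)$,
and no entry $q^5y$ or $q^6y$. Let $z'$ be obtained by deleting the pair in the first case,
and by replacing it with $qy$ in the second. If $z'$ is regular, then so is $z$.}
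\smallskip

Indeed, $T(z;t)$ preserves the image of $C$ (resp.\ $P$), and acts on it as $T(z';t)$. At
$t=y$ all cells are finite, and those of the pair are $CC^t$ (resp.\ $PP^t$) and the
identity. So $T(z;y)$ maps the whole of $\HH_n$ into that image. The induced map on the
quotient thus vanishes at $t=y$, and has no eigenvalue $1$ for generic $t$.

The cases $n\le1$ are trivial, so by induction a generic $z$ is regular. Taking
$z_{n-1}=q^3z_n$ shows in addition that $1$ is generically a simple eigenvalue of
$T(z;z_n)$. This operator is a rotation followed by $n-1$ swaps. Equations
(\ref{eq:exch}--\ref{eq:Vrec}) follow from uniqueness. Changing the sign of $z_i^{1/2}$
only changes the signs of $a,b$ in column $i$, so the reduced components of $V$ are
rational in $z$. They are homogeneous of degree $-p$, where $p$ is the number of links.

We also note that a generic point with a neighboring pair $(qy,y)$ is regular. For $n\ge3$,
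specialize the next variable in cyclic order to $q^{-3}y$ and use $(*)$. For $n=2$, the
eigenvalues of $T(qy,y;y)$ are $1$ and $x_c^2$.

\smallskip
{\em Step 2: the limits, assuming that $\Psi$ is polynomial in size $n$.} By
\eqref{eq:Qrec}, $V$ has a limit at $z_i=0$, in which the point $i$ is vacant. As $s\to0$,
we have $a,b\to0$ and $c\to1$, while $a',b'$ stay finite. The limit of $V$ is therefore
fixed by the transfer matrix of the other variables, which identifies it. Left-right
reflection of a cell sends $s$ to $q^3/s$. Hence $V(z_n^{-1},\ldots,z_1^{-1})$ is the mirror
image of $V(z)$, and the limit at infinity follows.

\smallskip
{\em Step 3: small sizes.} Write $z_j=e^{2i\theta_j}$ and $\theta_{jk}=\theta_j-\theta_k$.
For $n=2$ and $n=3$ respectively, the component of the link $(12)$ is
\[
\frac{\sin\lambda}{\cos\theta_{12}},\qquad
\frac{4\sin\lambda\,\cos(\theta_{23}+\lambda)\cos(\theta_{31}+\lambda)}
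{\cos2\theta_{12}+\cos2\theta_{23}+\cos2\theta_{31}+\sqrt2},
\]
and the other components are obtained by rotation. Indeed, substitution shows that these
vectors satisfy \eqref{eq:exch} and \eqref{eq:cyc}, so that they are fixed by $T(z;z_n)$.
The denominators are $Q$ up to a monomial, and $\Psi$ is polynomial. From now on $n\ge4$,
and the proposition is assumed in smaller sizes.

\smallskip
{\em Step 4: restriction to hyperplanes.} Consider the $n(n-1)$ hyperplanes
\begin{equation}\label{eq:hyp}
z_i=q^ez_j,\qquad i<j,\quad e\in\{2,3\}.
\end{equation}
Their generic points are regular. The restriction of $\Psi$ to one of them is computed from
\eqref{eq:Qrec} and \eqref{eq:Vrec} by moving $z_i$ to the left across the $z_k$, $i<k<j$.
If $(z_i,z_j)=(q^3y,y)$, each denominator $d(z_i,z_k)$ is cancelled by the factor
$d(z_k,y)$ of \eqref{eq:Qrec}. If $(z_i,z_j)=(qy,y/q)$, only the denominators $z_k-q^3y$
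survive. Moving $z_j$ to the right instead leaves only the denominators $z_k-q^5y$. Hence
all these restrictions are polynomial.

We claim that they agree on pairwise intersections. This is automatic when the generic
point of the intersection is regular. Generic variables can be moved out of the way by
invertible swaps, which leaves the following cases.
\begin{itemize}
\item The two pairs of indices are disjoint. Apply $(*)$ twice.
\item They share one index, and the three variables are, in order,
$(q^ey,y,q^{e-e'}y)$, $(q^ey,q^{e'}y,y)$ or $(q^4y,q^2y,y)$, with $e,e'\in\{2,3\}$. Apply
$(*)$ to the first two variables in the first case, and to the last two otherwise. What
remains of the triple is one variable, or a pair of ratio $q$, $q^2$ or $q^3$. The point is
therefore regular.
\item The three variables are $(q^{e+e'}y,q^{e'}y,y)$ with $e+e'\ge5$. For each of the two
hyperplanes, the third variable annihilates the prefactor in \eqref{eq:Qrec}, and it is not
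crossed by any swap. Both restrictions vanish.
\item The two pairs coincide, so that $z_i=z_j=0$. On reduced components the swaps are
finite at $z_i=0$, so we may take $j=i+1$. Both restrictions then vanish unless the pattern
contains the link $(ij)$. If it does, they equal $\prod_{k\ne i,j}z_k^2$ times the same
reduced component in size $n-2$, multiplied by $2\cos3\lambda$ and by $\sqrt2\,x_c$
respectively. These two constants are equal.
\end{itemize}
The same list shows that no three of the hyperplanes contain a common subspace of
codimension two.

\smallskip
{\em Step 5: gluing.} There is a polynomial vector $\tilde\Psi$ with all these restrictions.
To see this, treat the hyperplanes one at a time. The error on a new hyperplane vanishes on
its intersections with the previous ones. As these intersections are distinct, the error is
divisible by the product of the previous equations, and can be corrected. We may take
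$\tilde\Psi$ homogeneous of the same degree as $\Psi$. Since $\binom n2<n(n-1)$, we have
$\tilde\Psi_\varnothing=Q$.

The polynomial vector $\prod_{j<n}d(z_j,z_n)\,(T(z;z_n)-1)\tilde\Psi$ vanishes on all the
hyperplanes \eqref{eq:hyp}, and its coefficient of $\varnothing$ is zero. A reduced
component with $p\ge1$ links has degree $\binom n2+2(n-1)-p<n(n-1)$. So this vector is zero,
and $\tilde\Psi=QV$ by step 1.
\end{proof}

\subsection{Correlations as sums over subsets}
Let $u=(u_1,\ldots,u_k)$ and $z=(z_1,\ldots,z_L)$. Turn the vector $\Psi(z_L,\ldots,z_1)$ by
$180^\circ$, and glue it to the last $L$ points of $\Psi(u,z)$. This defines
\[
\Phi(u;z)\in\HH_k,\qquad \Phi_\varnothing(u;z)=Q(z)\,Q(z,u).
\]
It describes a cylinder with a hole whose sides carry the rapidities $u$.

For $A\subset\{1,\ldots,k\}$, write $u_A=(u_i)_{i\in A}$ and
\[
Q_A(z)=Q(z,u_A)\,Q(z,u_{A^c}).
\]
On the sector $\Sec=\{y\ne0:|\arg y|<5\pi/8\}$ we use principal powers, and define
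\[
S(y,w)=\frac{y^{4/3}-w^{4/3}}{y^{4/3}+w^{4/3}},\qquad f(y,w)=\frac{h(y,w)}{y-w}\,S(y,w).
\]
The function $f$ is symmetric, holomorphic and nowhere zero on $\Sec^2$. Finally, let
$u^{(r)}\in\Sec^{4r}$ be the sequence $(q^{-2},q^{-1},q,q^2)$ with each entry repeated $r$
times in place.

\begin{theorem}\label{thm}
There exist vectors $W_A(u)\in\HH_k$, rational in the $u_i^{1/2}$ over $\Q(e^{i\lambda})$,
which solve the finite linear system
\begin{equation}\label{eq:system}
\Phi(u;z_1,\ldots,z_L)=\sum_A W_A(u)\,Q_A(z_1,\ldots,z_L),\qquad 0\le L\le k/2,
\end{equation}
understood as identities of polynomials in $z$. For any such solution, \eqref{eq:system}
holds for all $L$, and
\begin{equation}\label{eq:main}
X(u)=\sum_A W_A(u)\prod_{i\in A,\ j\notin A}\frac1{f(u_i,u_j)}
\end{equation}
extends holomorphically to $\Sec^k$. For $k=4r$, one has
\[
Z^{(r)}=X(u^{(r)}).
\]
\end{theorem}

\begin{corollary}
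Every correlation, and in particular every value $G(v,v')$, belongs to
$\Q(\cos\frac\pi{24})$ and can be computed exactly in finitely many steps.
\end{corollary}

\begin{proof}[Proof of the corollary]
The vectors $V$, $\Phi$ and $W_A$ are obtained by finite linear algebra. Choose distinct
integers $n_j$ such that no denominator in \eqref{eq:main} vanishes identically on the curve
$u_j=u^{(r)}_je^{n_j\epsilon}$. On this curve each term is a Laurent series in $\epsilon$
with coefficients in $\Q(q^{1/2},q^{4/3})=\Q(e^{i\pi/24})$. The number $Z_\pi$ is the
constant term of their sum, and it is real. Now apply \eqref{eq:cut}.
\end{proof}

The proof of the theorem has three parts. We first work on a cylinder of fixed size, then let
the size grow, and finally return to the walks.

\subsubsection{Recurrence relations}\label{sec:rec}
Fix nonzero $u_1,\ldots,u_k$. Consider sequences $(F_L)_{L\ge0}$ in which $F_L$ is a symmetric
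polynomial in $L$ variables, of degree at most $2L+k-2$ in each. We call such a sequence
{\em stable}\/ if
\begin{align*}
F_L(q^3y,y,z)&=(1+q^3)^2y^2\prod_id(z_i,y)^2\prod_jd(u_j,y)\ F_{L-2}(z),\\
F_L(qy,y/q,z)&=2y^2\prod_i(z_i+y)^2\prod_j(u_j+y)\ F_{L-1}(y,z),\\
F_L(0,z)&=\prod_iz_i^2\prod_ju_j\ F_{L-1}(z),\qquad\quad [y^{2L+k-2}]\,F_L(y,z)=F_{L-1}(z).
\end{align*}
By \eqref{eq:Qrec}, each $Q_A$ is stable.

Each component $\Phi_\pi$ is stable too. It is a polynomial in $z$, because an occupied point
contributes one square root from each half of the cylinder. When two neighboring $z_i$'s are
exchanged, the two halves produce inverse swaps by \eqref{eq:exch}. These cancel, since a cell
is invariant under a half turn, and so $\Phi_\pi$ is symmetric. Next, \eqref{eq:special},
\eqref{eq:exch}, \eqref{eq:Vrec} and the injectivity of $C,P$ give
\[
C^tV(\ldots,y,q^3y,\ldots)=V(\ldots),\qquad P^tV(\ldots,y/q,qy,\ldots)=V(\ldots,y,\ldots).
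\]
Thus a map $C$ or $P$ produced by the lower half is absorbed by the upper half, where the pair
appears in the opposite order. With \eqref{eq:Qrec}, this proves the first two recurrences. The
degree bound and the last two recurrences follow from the limits in Prop.~\ref{prop}.

\begin{lemma}\label{lem:span}
A stable sequence is determined by its terms with $L\le k/2$. For generic $u$, the $Q_A$ span
the space of stable sequences.
\end{lemma}

\begin{proof}
Suppose that $F_0=\cdots=F_{L-1}=0$. The recurrences and symmetry imply
\begin{equation}\label{eq:first}
F_L=\prod_iz_i\prod_{i\ne j}(z_i-q^2z_j)(z_i-q^3z_j)\cdot\tilde F,
\end{equation}
and $F_L$ has degree at most $2L+k-3$ in each variable. So $\tilde F$ is symmetric of degree at
most $k-2L$ in each variable. It vanishes if $L>k/2$, and otherwise lies in a space of dimension
$\binom{k-L}L$. This proves the first statement, and bounds the dimension by the Fibonacci number
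\[
\phi_k=\sum_{L\le k/2}\binom{k-L}{L},\qquad \phi_0=\phi_1=1,\quad \phi_k=\phi_{k-1}+\phi_{k-2}.
\]

Let $n_k$ be the dimension of the span of the $Q_A$ for generic $u$. Clearly $n_0=n_1=1$, so it
suffices to show that $n_k\ge n_{k-1}+n_{k-2}$. Rank can only drop under specialization. We may
therefore take $(u_{k-1},u_k)=(qy,y/q)$, with $y,u_1,\ldots,u_{k-2}$ generic. On the span of the
$Q_A$, consider the evaluation map
\[
(F_L)_{L\ge0}\longmapsto\big(F_{L+1}(-y,z)\big)_{L\ge0}.
\]
Let $A\subset\{1,\ldots,k-2\}$. By \eqref{eq:Qrec}, $Q_{A\cup\{k-1,k\}}$ is a nonzero constant
times $\prod_i(z_i+y)$ times the product attached to $A\cup\{k-1\}$ and to the $k-1$ rapidities
$(u_1,\ldots,u_{k-2},y)$. All products for these rapidities occur, since complementary subsets
give the same product. Hence the kernel has dimension at least $n_{k-1}$.

On the other hand, $-y=q^3\cdot qy$ and $y/q=q^3\cdot(-y)$. The first relation of
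\eqref{eq:Qrec} thus applies to both factors of $Q_{A\cup\{k-1\}}(-y,z)$. It gives a nonzero
constant times $\prod_id(z_i,qy)\,d(z_i,-y)$ times the product attached to $A$ and to
$(u_1,\ldots,u_{k-2})$. Hence the image has dimension at least $n_{k-2}$.
\end{proof}

By the lemma, the system \eqref{eq:system} is solvable for generic $u$. It is therefore solvable
over the field of rational functions that contains its coefficients. Both sides of
\eqref{eq:system} are stable, so they then agree for all $L$.

\subsubsection{Large cylinders}
Define, for $y_1,\ldots,y_n\in\Sec$,
\[
R(y_1,\ldots,y_n)=\frac{Q(y_1,\ldots,y_n)}{\prod_{i<j}f(y_i,y_j)}
=\frac{\Pf\big(K(y_i,y_j)\big)}{\Pf\big(S(y_i,y_j)\big)} .
\]
The second equality is Schur's Pfaffian identity. The function $R$ is holomorphic on $\Sec^n$.

We shall twice use the following consequence of Cauchy's formula. If holomorphic functions
converge locally uniformly outside a proper analytic subset, then they converge locally uniformly
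everywhere.

\begin{lemma}\label{lem:limit}
$R$ is positive at positive arguments, and locally uniformly for $u\in\Sec^k$,
\[
\lim_{L\to\infty}R(1^L,u)/R(1^L)=(2/3)^{k/2}.
\]
\end{lemma}

\begin{proof}
For a skew matrix $M$ of either parity, $(\Pf M)^2=\det(1+M_{ij})$. Hence
$R^2=\det\tilde K/\det\tilde S$, where
\[
\tilde K(y,w)=(w/y)^{2/3}\big(1+K(y,w)\big),\qquad \tilde S(y,w)=(w/y)^{2/3}\big(1+S(y,w)\big).
\]
We have $1+K=\frac y{y+qw}+\frac y{y+w/q}$, and the Mellin transform of $1/(1+y)$ is
$\pi/\sin\pi\zeta$. With $\zeta=\frac23+i\kappa$, this gives for $y,w>0$
\[
\tilde S(y,w)=\int_{\mathbb R}(y/w)^{i\kappa}\,\nu\,d\kappa,\qquad
\tilde K(y,w)=\int_{\mathbb R}(y/w)^{i\kappa}\,\frac{\cos(\pi\zeta/4)}{\sin\pi\zeta}\,d\kappa
=\frac23\int_{\mathbb R}(y/w)^{i\kappa}(1+\sigma)\,\nu\,d\kappa,
\]
where
\[
\nu(\kappa)=\frac3{4\cosh(3\pi\kappa/4)},\qquad \sigma(\kappa)=\frac1{2\cos(\pi/3+i\pi\kappa/2)}.
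\]
Note that $\operatorname{Re}\sigma>0$ and $\sigma=O(e^{-\pi|\kappa|/2})$.

In the Hilbert space $L^2(\nu\,d\kappa)$, let $e_w(\kappa)=w^{-i\kappa}$, so that
$\tilde S(y,w)=\langle e_w,e_y\rangle$. For positive $y_i$, let $\pr$ be the orthogonal projection
onto the span of the $e_{y_i}$, with derivatives included at coinciding points. Then
\[
R^2=(2/3)^n\det\big(\pr(1+\sigma)\pr\big|_{\operatorname{im}\pr}\big).
\]
Since $\operatorname{Re}\sigma>0$, this compression is invertible, with inverse of norm at most
$1$. So $R$ is real and nonzero on the positive orthant. It tends to $1$ when all
$y_i/y_{i+1}\to\infty$, and is therefore positive.

Now let $\pr$ be the projection attached to $1^L$. Put $e_w^\perp=(1-\pr)e_w$ and
$\beta(y)=S(y,1)$. Cauchy's determinant gives
\begin{equation}\label{eq:cauchy}
\langle e_w^\perp,e_y\rangle=\langle e_w^\perp,e_y^\perp\rangle=\beta(y)^L\beta(w)^L\tilde S(y,w).
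\end{equation}
For the form defined by $1+\sigma$, the Schur complement with respect to $\operatorname{im}\pr$ is
\[
\langle e_w^\perp,e_y^\perp\rangle+
\big\langle\big(\sigma-\sigma\pr\,(\pr(1+\sigma)\pr)^{-1}\pr\sigma\big)e_w^\perp,\,e_y^\perp\big\rangle .
\]
The operator in the second term can be written $|\sigma|^{1/2}N_L|\sigma|^{1/2}$, with $N_L$
bounded uniformly in $L$. Set $g_L(w)=\beta(w)^{-L}|\sigma|^{1/2}e_w^\perp$. For generic positive
$u$, we obtain
\begin{equation}\label{eq:ratio}
\frac{R(1^L,u)^2}{R(1^L)^2}=\Big(\frac23\Big)^k\,
\frac{\det\big(\tilde S(u_i,u_j)+\langle N_L\,g_L(u_j),g_L(\bar u_i)\rangle\big)}
{\det\big(\tilde S(u_i,u_j)\big)} .
\end{equation}

Fourier inversion of \eqref{eq:cauchy} yields
\[
g_L(w)(\kappa)=\frac{|\sigma(\kappa)|^{1/2}}{2\pi\,\nu(\kappa)}
\int_0^\infty\beta(y)^L\,\tilde S(y,w)\,y^{-i\kappa}\,\frac{dy}y .
\]
This formula makes sense for all $w\in\Sec$. For $w$ in a compact subset of $\Sec$, choose
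$\pi/8<\alpha<3\pi/8$ with $\alpha+|\arg w|<3\pi/4$. The contour can be rotated to
$\arg y=-\alpha\operatorname{sign}\kappa$ without meeting a pole. On these rays $|\beta|<1$, and
$\tilde S(y,w)=O(\min(|y|,|y|^{-1})^{2/3})$. By dominated convergence, the integral is at most
$\delta_Le^{-\alpha|\kappa|}$ in modulus, where $\delta_L\to0$ uniformly on the compact set.
Moreover $|\sigma|/\nu=O(e^{\pi|\kappa|/4})$ and $2\alpha>\pi/4$. Thus $g_L$ is holomorphic on
$\Sec$ with values in $L^2(\nu\,d\kappa)$, and tends to zero locally uniformly.

Consequently \eqref{eq:ratio} holds on $\Sec^k$ by analytic continuation. Its r.h.s.\ tends to
$(2/3)^k$ away from the hypersurfaces $u_i=u_j$ and $u_i=q^3u_j$. Its l.h.s.\ is holomorphic, so
the convergence holds everywhere. Positivity at positive $u$ fixes the sign of the square root.
\end{proof}

Define
\[
X_L(u)=\frac{\Phi(u;1^L)}{Q(1^L)\,Q(1^L,u)} .
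\]
By Lemma~\ref{lem:limit}, $X_L$ is holomorphic near any given compact subset of $\Sec^k$ once $L$
is large. By the same lemma,
\begin{equation}\label{eq:Qlimit}
\frac{Q_A(1^L)}{Q(1^L)Q(1^L,u)}
=\frac{R(1^L,u_A)\,R(1^L,u_{A^c})}{R(1^L)\,R(1^L,u)}\prod_{i\in A,\,j\notin A}\frac1{f(u_i,u_j)}
\ \longrightarrow\prod_{i\in A,\,j\notin A}\frac1{f(u_i,u_j)} .
\end{equation}
So \eqref{eq:system} gives $X_L\to X$ outside the poles of the $W_A$, and hence everywhere. In
particular $X$ is holomorphic on $\Sec^k$.

\subsubsection{Return to the walks}\label{sec:return}
It remains to prove that $X_L(u^{(r)})\to Z^{(r)}$. We first identify $X_L(u^{(r)})$ for $L>r$.

Start from $V(z)$, and insert the pair $(q^3t,t)$ just before $z_1$ by \eqref{eq:Vrec}. Move $t$
across all the $z_i$ by \eqref{eq:exch}, and bring it to the first position by \eqref{eq:cyc}.
This attaches a row of cells $B(z_i/t)$ whose two ends are left open. By iteration,
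\begin{equation}\label{eq:rows}
V(t_m,\ldots,t_1,\ q^3t_1,\ldots,q^3t_m,\ z)
\end{equation}
is $V(z)$ with $m$ open rows attached. This holds for generic $t,z$. It extends by continuity to
$z=1^L$, $m=2r$ and
\[
t_1=\cdots=t_r=q^{-1},\qquad t_{r+1}=\cdots=t_{2r}=q^{-2},
\]
where the relevant values of $Q$ are nonzero by \eqref{eq:Qrec} and Lemma~\ref{lem:limit}.

By sect.~\ref{sec:cyl}, $V(1^L)$ counts arcs in a half-cylinder. The open rows are rows of the
honeycomb lattice, the first $r$ leaning to the left and the last $r$ to the right. After gluing
the upper half-cylinder, we therefore obtain the weights of arcs on the cylinder slit along the two
left sides of $\Lambda_r$.

The rapidities along the slit are $(q^{-2},q^{-1},q^2,q)$, each repeated $r$ times. They arise from
$u^{(r)}$ by $r^2$ swaps $B(q)$. Let $\mathbf B$ be the product of these swaps. By \eqref{eq:exch},
the vector of the slit is $\mathbf B\,X_L(u^{(r)})$. Geometrically, $\mathbf B$ fills $\Lambda_r$
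with its $r^2$ unit rhombi. So the vector of the slit is also obtained by applying $\mathbf B$ to
the vector of exterior weights of $\Lambda_r$ on the cylinder. Since $B(q)$ is invertible, with
inverse $B(1/q)$, the latter vector is $X_L(u^{(r)})$.

Call an exterior arc {\em winding}\/ if closing it inside $\Lambda_r$ gives a noncontractible
polygon. A family without winding arcs lifts to a family in the plane, and distinct families have
distinct lifts. Every planar family is such a lift when $L$ is large. These families therefore
contribute $Z_\pi$ in the limit. As $X_L(u^{(r)})$ converges, this also shows that $Z_\pi$ is
finite.

Finally, close the winding arcs between two given ports by a fixed path inside $\Lambda_r$. This
shows that their total weight is at most $x_c^{-2r^2}E_L$. The total weight of all arcs between two
ports is a component of $X_L(u^{(r)})$, and is thus bounded in $L$. Dropping mutual avoidance, we
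find that the families containing a winding arc contribute $O(E_L)$. This tends to zero by
\eqref{eq:wind}, and Thm.~\ref{thm} is proved. \qed

\section{Conclusion}
We have reduced every local correlation of critical honeycomb walks to the finite sum
\eqref{eq:main}. The coefficients $W_A$ are determined on cylinders of circumference at most $k/2$,
and the passage to infinite volume is entirely contained in the elementary function $f$. Several
questions are left open:
\begin{itemize}
\item The $W_A$ are defined by a linear system whose size grows exponentially with $k$. A closed
form, for example a multiple integral as in \cite{JM}, would be more useful at large distances. In
particular we have not derived the predicted decay $G(v,v')\approx|v-v'|^{-5/24}$.
\item Formula \eqref{eq:main} should also give the correlations of the weighted walks of \cite{GM}
on other rhombic tilings. This would require the analogue of \eqref{eq:wind}.
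\item The argument relies on the symmetry of $\Phi$ in $z$, which comes from gluing two
half-cylinders. It does not apply as it stands to boundary correlations.
\end{itemize}

\appendix
\section{The first two values}\label{app}
\subsection*{Distance one}
Take $k=2$ and $u=(t,q^3t)$, and put
\[
\Delta_t(z)=\frac{Q(z,t)\,Q(z,q^3t)}{Q(z)^2\prod_id(z_i,t)} .
\]
By \eqref{eq:rows}, the ratio $\Phi_{(12)}/\Phi_\varnothing$ equals $1$ for $L=0$, and equals the
weight $c$ of $B(z_1/t)$ for $L=1$. In both cases it agrees with $(1+\sqrt2)\Delta_t-\sqrt2$. By
Lemma~\ref{lem:span} the two agree for all $L$; this is the one-edge formula of \cite{OA2}. From
\eqref{eq:Qlimit} and
\[
f(e^{i\theta},e^{-i\theta})=\frac{(2\cos2\theta+\sqrt2)\tan(4\theta/3)}{2\sin\theta}
\]
we get $\Delta_t(1^L)\to2/3$. Take $t=q^{-1}$ and argue as in sect.~\ref{sec:return}, with a slit of
length one. The polygons through a given edge then have total weight $(2-\sqrt2)/3=2x_c^2/3$.
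Removing that edge, and adding the walk with one step, gives $G_1=5x_c/3$.

\subsection*{Distance two}
Let $v_1,v_3$ have the common neighbor $v_2$. By symmetry, the polygons which use two given edges at
$v_2$ have weight $x_c^2/3$. Those which visit both ends of a given edge without using it have
weight $x_c^2Y_\infty$, where $Y_\infty=Z_{(12)(34)}$ for $r=1$. A walk from $v_1$ to $v_3$ either
avoids $v_2$, or is the walk $v_1v_2v_3$, or uses exactly one of the edges $v_1v_2$, $v_2v_3$. In
the first and third cases it corresponds to a polygon through $v_2$, and we find
\begin{equation}\label{eq:G2}
G_2=\tfrac13+x_c^2+2x_c^2\big(\tfrac13-Y_\infty\big).
\end{equation}

Let $Y=\Phi_{(12)(34)}/\Phi_\varnothing$ at $u=u^{(1)}$. The $Q_A$ do not span all stable sequences
at this point, so we deform it to
\[
u=(q^{-2}e^{-2i\epsilon},\ q^{-1}e^{2i\epsilon},\ qe^{-2i\epsilon},\ q^2e^{2i\epsilon}).
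\]
Up to a constant, $\Phi_\varnothing$ is $D=Q(z)^2\prod_id(z_i,u_1)\,d(z_i,u_2)$. Each of
\[
\Sigma=2-\Delta_{u_1}-\Delta_{u_2},\qquad \Gamma=\frac{Q_{\{1,2\}}}{(2+\sqrt2)D},\qquad
H=\frac{Q_{\{1,4\}}}D-(2-\sqrt2)\Sigma
\]
is a stable sequence divided by $D$. By \eqref{eq:first}, such a quotient is determined by its terms
with $L=0,1$ and by its value at $z=(1,1)$. To compute these we only need $Q$ in sizes $2,3,4$. In
terms of monomial symmetric functions, these are
\[
m_1,\qquad m_{21}+2\sqrt2\,m_{111},\qquad m_{321}+2\sqrt2\,(m_{3111}+m_{222})+(4+2\sqrt2)\,m_{2211}.
\]
The three tests show that $H=0$ at $\epsilon=0$. Hence $H'=\partial_\epsilon H|_{\epsilon=0}$ is
again a stable sequence divided by $D$. With $\chi=(z_1+z_1^{-1})/2$ and $\eta=1/\sqrt2$, the values
at $\epsilon=0$ are
\[
\renewcommand{\arraystretch}{2.1}
\begin{array}{c|c|c|c|c}
&L=0&L=1&z=(1,1)&z=1^L,\ L\to\infty\\\hline
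\Sigma&0&\dfrac1{\chi+\eta}&1-\dfrac{\sqrt2}4&\dfrac23\\
\Gamma&1&\dfrac{(2+\sqrt2)\chi^2+3\chi+3-\sqrt2}{(2+\sqrt2)(\chi+1)(\chi+\eta)}
&\dfrac{11-6\sqrt2}4&\dfrac{16}{27}\\
H'&-4\sqrt2&\dfrac{4\sqrt2}{\chi+\eta}-4\sqrt2&\dfrac{5\sqrt2-11}2
&4\sqrt2-\dfrac83-\dfrac{128(2-\sqrt2)}{9\sqrt3}\\
Y&1&\dfrac{(\chi-1)(\chi-\eta)}{(\chi+1)(\chi+\eta)}&0&Y_\infty
\end{array}
\]
The last column comes from \eqref{eq:Qlimit}, which may be differentiated because the convergence is
locally uniform. The first two entries for $Y$ come from applying $B_3(1/q)$ to \eqref{eq:rows} with
$m=2$. The third entry vanishes because on the cylinder with $L=2$, both arcs would need the same
vertical edge. The first three columns give, for all $L$,
\[
Y=-2-2\sqrt2+\sqrt2\,\Sigma+(3+2\sqrt2)\,\Gamma+\frac{7+5\sqrt2}2\big(H'+4\sqrt2-4\sqrt2\,\Sigma\big).
\]
The last column then yields
\[
Y_\infty=\frac{462+320\sqrt2-256\sqrt3-192\sqrt6}{27}=0.031159\ldots,
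\]
and \eqref{eq:G2} gives the value of $G_2$ in \eqref{eq:values}.

\begin{thebibliography}{DFZJ}
\bibitem[DCS]{DCS} H.~Duminil-Copin and S.~Smirnov, \emph{The connective constant of the honeycomb
lattice equals $\sqrt{2+\sqrt2}$}, Ann. of Math. \textbf{175} (2012), 1653--1665.
\bibitem[DFZJ]{DFZJ} P.~Di~Francesco and P.~Zinn-Justin, \emph{Around the Razumov--Stroganov
conjecture: proof of a multi-parameter sum rule}, Electron. J. Combin. \textbf{12} (2005), R6.
\bibitem[FN]{FN} G.~Z.~Feh\'er and B.~Nienhuis, \emph{Currents in the dilute $O(n=1)$ model},
arXiv:1510.02721.
\bibitem[GN]{GN} A.~Garbali and B.~Nienhuis, \emph{The dilute Temperley--Lieb $O(1)$ loop model on a
semi infinite strip: the ground state}, J. Stat. Mech. (2017), 043108.
\bibitem[GM]{GM} A.~Glazman and I.~Manolescu, \emph{Self-avoiding walk on $\mathbb Z^2$ with
Yang--Baxter weights: universality of critical fugacity and 2-point function}, Ann. Inst. Henri
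Poincar\'e Probab. Stat. \textbf{56} (2020), 2281--2300.
\bibitem[IK]{IK} A.~G.~Izergin and V.~E.~Korepin, \emph{The inverse scattering method approach to the
quantum Shabat--Mikhailov model}, Comm. Math. Phys. \textbf{79} (1981), 303--316.
\bibitem[JM]{JM} M.~Jimbo and T.~Miwa, \emph{Quantum KZ equation with $|q|=1$ and correlation
functions of the XXZ model in the gapless regime}, J. Phys. A \textbf{29} (1996), 2923--2958.
\bibitem[MS]{MS} N.~Madras and G.~Slade, \emph{The self-avoiding walk}, Birkh\"auser, 1993.
\bibitem[MDP]{MDP} A.~Morin-Duchesne and P.~A.~Pearce, \emph{Fusion hierarchies, $T$-systems and
$Y$-systems for the dilute $A_2^{(2)}$ loop models}, arXiv:1905.07973.
\bibitem[Ni82]{Ni82} B.~Nienhuis, \emph{Exact critical point and critical exponents of $O(n)$ models in
two dimensions}, Phys. Rev. Lett. \textbf{49} (1982), 1062--1065.
\bibitem[Ni90]{Ni90} B.~Nienhuis, \emph{Critical and multicritical $O(n)$ models}, Physica A
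\textbf{163} (1990), 152--157.
\bibitem[OA1]{OA1} OpenAI, \emph{Radial transfer estimates and polygon length laws for honeycomb
walks}, preprint 237.1, September 2026, \texttt{github.com/openai/math}.
\bibitem[OA2]{OA2} OpenAI, \emph{Cylinder amplitudes and logarithmic bridge-length windows on the
honeycomb lattice}, preprint 237.6, September 2026, \texttt{github.com/openai/math}.
\bibitem[ZJ]{ZJ} P.~Zinn-Justin, \emph{Quiver varieties and the quantum Knizhnik--Zamolodchikov
equation}, Theoret. and Math. Phys. \textbf{185} (2015), 1741--1758.
\end{thebibliography}
\end{document}
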